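\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\nn}{\mathbf n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\begin{center}
{\LARGE On weighted transplantation and convergence\\[.2cm]
for Jacobi expansions of arbitrary rank}\\[.4cm]
(Claude. Autonomous unpublished manuscript)
\end{center}

\bigskip
{\bf Abstract.}
A weighted transplantation theorem is proved for the Heckman--Opdam polynomials of any root system with positive multiplicities. The transplantation operator is written as a finite sum of products of Calder\'on--Zygmund operators acting along subspaces. This gives the exact range of $p$ for mean convergence of polyhedral partial sums, and a Carleson--Hunt theorem. In particular, both convergence problems are settled, with sharp exponents, for zonal expansions on irreducible simply connected compact symmetric spaces of every rank. The method also yields transplantation for the Dunkl transform of every finite reflection group, and hence the $L^p$-boundedness of the wave operators of the Calogero--Moser many-body system.

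\bigskip
{\bf AMS subject classifications.} 42C10, 33C52, 43A90, 42B20, 81U10

\section{Introduction}

For Jacobi series in one variable the basic $L^p$ questions were answered long ago. Pollard \cite{Po} found the range of mean convergence. Askey \cite{As} and Muckenhoupt \cite{Mu} proved transplantation theorems. The Carleson--Hunt theorem was carried over by Gilbert \cite{Gi} and Badkov \cite{Ba}, with an exponent which is sharp by Meaney \cite{Me}. These results cover zonal functions on compact symmetric spaces of rank one.

\medskip\noindent
In higher rank, polyhedral partial sums have been studied for central functions on compact Lie groups. See Stanton \cite{St} and Stanton and Tomas \cite{STo} for mean convergence, and Colzani, Giulini, Travaglini and Vignati \cite{CGTV} for pointwise convergence. There Weyl's character formula turns the expansion into a trigonometric series. A general symmetric space has no such formula. As far as we know, all three questions have remained open, except where the spherical functions reduce to exponentials or to polynomials in one variable. We answer them for the Jacobi polynomials of Heckman and Opdam \cite{HS}.

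\medskip\noindent
Let $\fa$ be a Euclidean space of dimension $n$ and $\Lambda\subset\fa$ a lattice on which the scalar product is rational. Let $R\subset\Lambda$ be a root system with $\ip{\lambda}{\alpha^\vee}\in\mathbb Z$ for $\lambda\in\Lambda$, $\alpha\in R$, where $\alpha^\vee=2\alpha/|\alpha|^2$. It may be non-reduced and need not span $\fa$. We write $W$ for the Weyl group, $R_+$ for a positive system and $\Lambda_+$ for the dominant elements of $\Lambda$, and fix $W$-invariant multiplicities $k_\alpha>0$. On the torus $\T=\fa/2\pi\Lambda^*$, with normalized measure $dx$, put
$$e^\lambda(x)=e^{i\ip{\lambda}{x}},\qquad \delta=\prod_{\alpha\in R_+}|1-e^\alpha|^{2k_\alpha}.$$
Let $C(\lambda)={\rm conv}(W\lambda)\cap(\lambda+\mathbb ZR)$. For $\lambda\in\Lambda_+$ the Jacobi polynomial $P_\lambda$ is obtained by orthogonalizing $\sum_{\mu\in W\lambda}e^\mu$ in $L^2(\delta)$ against the $e^\mu$ with $\mu\in C(\lambda)\setminus W\lambda$. The functions
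$$\varphi_\lambda=\delta^{1/2}P_\lambda/\|P_\lambda\|_{L^2(\delta)},\qquad\lambda\in\Lambda_+,$$
form an orthonormal basis of the $W$-invariant part of $L^2(\T)$.

Let $\Pi$ be a $W$-invariant convex polytope with vertices in $\Lambda$ and with $0$ in its interior. For $W$-invariant $f$ the partial sums are
$$S_Nf=\sum_{\lambda\in\Lambda_+\cap N\Pi}\|P_\lambda\|_{L^2(\delta)}^{-2}\Big(\int f\,\overline{P_\lambda}\,\delta\,dx\Big)P_\lambda .$$

\noindent
{\bf Remarks.} 1) Type $BC_1$ gives the classical Jacobi polynomials and type $A$ the Jack polynomials. Let $U/K$ be a simply connected compact symmetric space with restricted roots $\beta$ of multiplicity $m_\beta$. Take $R=\{2\beta\}$, $k_{2\beta}=m_\beta/2$, and for $\Lambda$ the weight lattice of $R$. Then the $K$-invariant (zonal) functions in $L^p(U/K)$ are the $W$-invariant functions in $L^p(\delta)$, and the $P_\lambda$ are multiples of the spherical functions \cite{HS}.

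\medskip\noindent
2) Our strategy is the one Stempak and Trebels \cite[Section 4]{ST} used for Laguerre multipliers. The identity
\begin{equation}\label{conv}
\|f\|_{L^p(\delta)}=\|\delta^{1/2}f\|_{L^p(v)},\qquad v=\delta^{1-p/2},
\end{equation}
trades the orthogonality measure for a power weight. A {\it weighted} transplantation theorem, built from elementary steps, then moves the multiplier problem to a simpler member of the family. In \cite{ST} a step changes the order of the Laguerre functions. Here a step removes roots.

\bigskip\noindent
Let $1<p<\infty$. A weight is a positive function $v$ with $v$ and $v^{1-p'}$ locally integrable. For $0\ne\nu\in\fa$ we write $v\in A_p(\nu)$ if the functions $t\mapsto v(x+t\nu)$ satisfy Muckenhoupt's $A_p$ condition on $\R$, uniformly for almost all $x$. Put
$$\gamma=\sum_{\alpha\in R_+}k_\alpha,\qquad \kappa(\nu)=\sum_{\alpha\in R_+,\ \ip{\alpha}{\nu}\neq0}k_\alpha .$$
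On a line of direction $\nu$, $\delta^\sigma$ is a constant times a geometric mean of the weights $|\sin\frac12\ip{\alpha}{x+t\nu}|^{2\sigma\kappa(\nu)}$. So H\"older's inequality gives
\begin{equation}\label{power}
\delta^\sigma\in A_p(\nu)\quad\mbox{if}\quad -1<2\sigma\kappa(\nu)<p-1 .
\end{equation}
The main results, proved in Sections 3 and 4, are the following.

\begin{theorem}
Let $1<p<\infty$ and let $v$ be a $W$-invariant weight on $\T$ with $v\in A_p(\alpha)$ for all $\alpha\in R$. Then, for all finite sums,
$$C^{-1}\Big\|\sum_{\lambda\in\Lambda_+}c_\lambda e^\lambda\Big\|_{L^p(v)}\le\Big\|\sum_{\lambda\in\Lambda_+}c_\lambda\varphi_\lambda\Big\|_{L^p(v)}\le C\Big\|\sum_{\lambda\in\Lambda_+}c_\lambda e^\lambda\Big\|_{L^p(v)} .$$
\end{theorem}

\begin{theorem}
a) Let $1<p<\infty$ and let $\kappa$ be the maximum of $\kappa(\nu)$ over the normals $\nu$ of the facets of $\Pi$. Then $S_Nf\to f$ in $L^p(\delta)$ for every $W$-invariant $f\in L^p(\delta)$ if and only if
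\begin{equation}\label{range}
\Big|\frac1p-\frac12\Big|<\frac1{4\kappa+2}.
\end{equation}

\noindent
b) If $f$ is $W$-invariant and $\delta^{1/2}f\in L^q(\T)$ for some $q>1$, then $S_Nf\to f$ almost everywhere. If $R$ is irreducible and spans $\fa$, this applies to every $W$-invariant $f\in L^p(\delta)$ with
$$p>p_0=\frac{n+2\gamma}{n+\gamma}.$$

\noindent
c) Let $R$ be irreducible and span $\fa$, and let some vertex of $\Pi$ be orthogonal to no root. Then there is a $W$-invariant $f\in L^{p_0}(\delta)$ whose partial sums are unbounded on a set of positive measure.
\end{theorem}

\noindent
{\bf Remarks.} 1) The outer terms in Theorem 1.1 do not depend on $k$, so one can transplant between any two positive multiplicity functions. Also, for $|1/p-1/2|<1/(4\gamma+2)$, a sequence on $\Lambda_+$ is a Jacobi multiplier on $L^p(\delta)$ exactly when its extension by zero is a Fourier multiplier on $L^p(\delta^{1-p/2})$. This is the counterpart of \cite[Corollary 4.3]{ST}.

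\medskip\noindent
2) For the classical polynomials with parameters $a\ge b>-1/2$ one has $\kappa=a+1/2$, and (\ref{range}) is Pollard's interval. For symmetric spaces Theorem 1.2 takes the following form.

\begin{corollary}
Let $U/K$ be an irreducible simply connected compact symmetric space of dimension $d$ and rank $n$. Let $\Pi$ be the convex hull of the Weyl orbit of a strictly dominant weight, and let $m$ be the largest total multiplicity of the positive restricted roots involving a given simple root. Let $1<p<\infty$.

\medskip\noindent
a) $S_Nf\to f$ in norm for all zonal $f\in L^p$ if and only if $|1/p-1/2|<1/(2m+2)$.

\medskip\noindent
b) $S_Nf\to f$ a.e.\ for all zonal $f\in L^p$ if and only if $p>2d/(d+n)$.
\end{corollary}

\noindent
On $SU(3)/SO(3)$, for instance, the two ranges are $3/2<p<3$ and $p>10/7$.

\bigskip\noindent
Section 2 collects what we need about non-symmetric Jacobi polynomials. In Section 3 we show that transplantation from a parabolic subsystem, restricted to a suitable cone of frequencies, is a Calder\'on--Zygmund operator; Theorem 1.1 follows by induction. Section 4 treats convergence. Section 5 carries the argument over to the Dunkl transform and the Calogero--Moser system. The standard facts on $A_p$ weights which we use can be found in \cite{GR}.

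\section{On non-symmetric Jacobi polynomials}

These polynomials are treated by Opdam \cite{Op}, and Lemma 2.1 below is a form of the intertwining relations of Cherednik \cite{Ch} and Sahi \cite{Sa}. We need a version with a movable base point, so we include the proofs.

A {\it wall} is a hyperplane $H=\{z\in\fa:\ip{z}{\alpha^\vee}=j\}$ with $\alpha\in R_+$, $j\in\mathbb Z$. The components of the complement of the walls are the {\it alcoves}. Let $s_H$ be the reflection in $H$, and let $k_H=\sum k_\alpha|\alpha|$, summed over the one or two $\alpha\in R_+$ for which $H$ has the above form. Let $\nn_H(z)$ be the unit normal of $H$ pointing to the side of $z$, with $\nn_H(z)=0$ for $z\in H$.

The affine maps $gz=wz+\mu$, $w\in W$, $\mu\in\Lambda$, form a group $G$. It permutes the walls, preserves $k_H$ and contains all $s_H$, so it is transitive on the alcoves. It acts unitarily on $L^2(\T)$ and on $L^2(\delta)$ by
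$$(gf)(x)=e^\mu(x)f(w^{-1}x),\qquad\mbox{so that}\quad ge^\lambda=e^{g\lambda}.$$
For a point $o$ on no wall define a vector of operators by
\begin{equation}\label{Y}
Y^oe^\lambda=\lambda e^\lambda+\frac12\sum_Hk_H\big(\nn_H(\lambda)-\nn_H(o)\big)e^{s_H\lambda}.
\end{equation}
It depends only on the alcove of $o$, and $Y^{go}g=g(wY^o+\mu)$. If $0<\ip{o}{\alpha^\vee}<1$ on $R_+$, summing geometric series shows that $Y^o$ is Cherednik's operator
$$-i\nabla+\sum_{\alpha\in R_+}k_\alpha\alpha\Big(\frac{1}{1-e^{-\alpha}}(1-s_\alpha)-\frac12\Big)
=\delta^{-1/2}\Big(-i\nabla-\sum_{\alpha\in R_+}\frac{k_\alpha\alpha}{1-e^{-\alpha}}\,s_\alpha\Big)\delta^{1/2}.$$
The second form shows that its components are symmetric on trigonometric polynomials in $L^2(\delta)$; the integrals converge because $k_\alpha>0$. By covariance, symmetry holds for every $o$.

Two kinds of walls contribute to (\ref{Y}). Those separating $\lambda$ from $o$ satisfy $|s_H\lambda-o|<|\lambda-o|$. Those through $\lambda$ give the diagonal entry
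\begin{equation}\label{eig}
\lambda^o=\lambda+\frac12\sum_{\alpha\in R_+}k_\alpha\,{\rm sgn}\ip{\lambda-o}{\alpha}\,\alpha .
\end{equation}
The map $\lambda\mapsto\lambda^o$ is injective, since $\ip{\lambda^o-\mu^o}{\lambda-\mu}\ge|\lambda-\mu|^2$.

Now orthonormalize the $e^\lambda$ in $L^2(\delta)$ in order of increasing $|\lambda-o|$, with positive leading coefficients, and call the result $E^o_\lambda$. As $Y^o$ is triangular and symmetric, $Y^oE^o_\lambda=\lambda^oE^o_\lambda$. By injectivity $E^o_\lambda$ depends only on the alcove of $o$, and not on how ties are broken. In particular its frequencies other than $\lambda$ are strictly closer to $o$ than $\lambda$ is. Moreover
\begin{equation}\label{cov}
gE^o_\lambda=E^{go}_{g\lambda},\qquad g(\lambda^o)=(g\lambda)^{go},\qquad g\in G.
\end{equation}
Let $h_H$ be the signed distance to $H$ which is positive at $o$, and put $b_H=k_H/(2h_H)$.

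\begin{lemma}
Let $s=s_H$ and suppose that $H$ is the only wall between $o$ and $so$. Put $b=b_H(\lambda^o)$. If $\lambda\notin H$, then $\lambda^{so}=\lambda^o$ and $|b|<1$. If $\lambda\in H$, then $b=-1$. In both cases
\begin{align}
\sqrt{1-b^2}\,E^{so}_\lambda&=E^o_\lambda+b\,sE^o_\lambda,\label{cross}\\
sE^o_\lambda&=-b\,E^o_\lambda+\sqrt{1-b^2}\,E^o_{s\lambda}.\label{refl}
\end{align}
\end{lemma}

\pf Write $E=E^o_\lambda$, $\nn=\nn_H(o)$ and $h=h_H(\lambda^o)$. By (\ref{cov}), $sE=E^{so}_{s\lambda}$ is an eigenfunction of $Y^{so}$ with eigenvalue $(s\lambda)^{so}=\lambda^o-2h\nn$. If $\lambda\notin H$, then (\ref{eig}) gives $\lambda^{so}=\lambda^o$, and injectivity gives $h\ne0$. If $\lambda\in H$, then (\ref{eig}) gives $\lambda^{so}=\lambda^o+k_H\nn$, so $2h=-k_H$.

From (\ref{Y}) we have $Y^{so}=Y^o+k_H\nn\,s$. Hence $q=E+b\,sE$ satisfies $Y^{so}q=\lambda^oq$. It is therefore orthogonal to $sE$, and $\|q\|^2=1-b^2$. This proves (\ref{cross}) for $\lambda\in H$.

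For $\lambda\notin H$ we get $q=cE^{so}_\lambda$, where $c$ is the scalar product of $E^o_\lambda$ and $E^{so}_\lambda$. To show $c>0$ we may interchange $o$ and $so$, and so assume that $\lambda$ lies on the side of $o$. Then $|s\lambda-o|>|\lambda-o|$, so $e^\lambda$ does not occur in $sE$. Comparing coefficients of $e^\lambda$ gives $c>0$, hence (\ref{cross}) and $|b|<1$. Applying $s$ to (\ref{cross}) gives (\ref{refl}).

\bigskip\noindent
We now fix $o$ with $-1<\ip{o}{\alpha^\vee}<0$ on $R_+$, and write
$$E_\lambda=E^o_\lambda,\qquad \tilde\lambda=\lambda^o,\qquad\psi_\lambda=\delta^{1/2}E_\lambda .$$
The $\psi_\lambda$, $\lambda\in\Lambda$, form an orthonormal basis of $L^2(\T)$, and $|\tilde\lambda-\lambda|\le C$. For $\lambda\in\Lambda_+$ we have $\tilde\lambda=\lambda+\rho$, where $\rho=\frac12\sum_{R_+}k_\alpha\alpha$.

For this $o$, the frequencies of $Y^oe^\mu$ lie in $C(\mu)$. Hence the span of the $e^\mu$, $\mu\in C(\lambda)$, is invariant under $Y^o$ and equals the span of the $E_\mu$, $\mu\in C(\lambda)$. The same holds for $C(\lambda)\setminus W\lambda$. Taking the orthogonal complement, we see that the span of the $E_\mu$, $\mu\in W\lambda$, is $W$-stable and contains $P_\lambda$. The next lemma is equivalent to a known ratio of norms, cf.\ \cite{Op}.

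\begin{lemma}
Let $\lambda\in\Lambda_+$ and write $\varphi_\lambda=\sum_{\mu\in W\lambda}a_\mu\psi_\mu$. Then
$$a_\lambda=|W|^{-1/2}\prod_{H\ni0}\Big(1+\frac{k_H}{2\,{\rm dist}(\lambda+\rho,H)}\Big)^{1/2}.$$
\end{lemma}

\pf Since $\lambda$ is the point of $W\lambda$ farthest from $o$, comparing coefficients of $e^\lambda$ gives $a_\lambda>0$. With $\Phi=\prod_{H\ni0}(1-b_H)$, we must show $a_\lambda^2=\Phi(\tilde\lambda)/|W|$.

Let $s=s_H$ be a simple reflection, $s\mu\ne\mu$ and $b=b_H(\tilde\mu)$. Then $\widetilde{s\mu}=s\tilde\mu$. The invariance of $\varphi_\lambda$ and (\ref{refl}) give $a_{s\mu}=\big(\frac{1+b}{1-b}\big)^{1/2}a_\mu$. Also $\Phi(s\tilde\mu)=\frac{1+b}{1-b}\Phi(\tilde\mu)$, because $s$ permutes the other factors of $\Phi$. Following a reduced word, we obtain
$$a_{w\lambda}^2/a_\lambda^2=\Phi(w\tilde\lambda)/\Phi(\tilde\lambda)$$
whenever $w$ is the shortest element of its coset modulo the stabilizer of $\lambda$.

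Any other $w$ sends some simple root orthogonal to $\lambda$ to a negative root. For the corresponding wall $b_H(\tilde\lambda)=-1$, so $b_{wH}(w\tilde\lambda)=1$ and $\Phi(w\tilde\lambda)=0$. Thus
$$1=\sum_\mu a_\mu^2=a_\lambda^2\,\Phi(\tilde\lambda)^{-1}\sum_{w\in W}\Phi(w\tilde\lambda).$$
Finally, $\sum_w\Phi(wz)$ times $\prod_{H\ni0}h_H(z)$ is an alternating polynomial whose degree does not exceed that of this product. So $\sum_w\Phi(wz)$ is constant, and letting $z\to\infty$ shows that it equals $|W|$.

\bigskip\noindent
The only pointwise information we need is a bound for Christoffel functions. Its proof is the usual one for doubling weights, cf.\ Mastroianni and Totik \cite{MT}.

\begin{lemma}
There is $0<\eta\le1$ such that for $N\ge1$
$$\sum_{|\lambda|\le N}|\psi_\lambda(x)|^2\le CN^n,\qquad \sum_{|\lambda|\le N}|\psi_\lambda(x)-\psi_\lambda(y)|^2\le CN^n(N|x-y|)^{2\eta}.$$
\end{lemma}

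\pf Put $\omega=\prod_{R_+}(|1-e^\alpha|+1/N)^{k_\alpha}$, so that $\omega(x)\le C(1+N|x-y|)^\gamma\omega(y)$. Let $t$ be a polynomial with frequencies in $|\mu|\le N$ and $\|t\|_{L^2(\delta)}=1$. Let $A=\max\omega|t|$ be attained at $x_0$. Since $t$ is reproduced by convolution with a Schwartz function at scale $1/N$, we have $\omega|\nabla t|\le CNA$. Hence $\omega(x_0)|t|\ge A/2$ on a ball of radius $c/N$ about $x_0$.

On at least half of this ball all $|1-e^\alpha|$ exceed $c'/N$, and there $\delta\ge c''\omega(x_0)^2$. It follows that $A\le CN^{n/2}$. Moreover, with $\eta=\min(1,\min k_\alpha)$,
$$|\delta^{1/2}(x)-\delta^{1/2}(y)|\le C(N|x-y|)^\eta\omega(x),\qquad N|x-y|\le1 .$$
So $F=\delta^{1/2}t$ satisfies $|F|\le CN^{n/2}$ and $|F(x)-F(y)|\le CN^{n/2}(N|x-y|)^\eta$. The lemma follows by duality in $\ell^2$.

\bigskip\noindent
For $\theta\in\fa$ put
$$Z=Z(\theta)=\{\alpha\in R:\ip{\alpha}{\theta}=0\},\qquad R_\theta=\{\alpha\in R:\ip{\alpha}{\theta}>0\}.$$
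Then $Z$ is a root system and its Weyl group $W_Z$ permutes $R_\theta$. Objects formed from $Z$, with the same lattice, multiplicities and base point, carry the label $Z$. For the empty system, $\psi^\emptyset_\lambda=e^\lambda$. Let
$$D=\prod_{\alpha\in R_\theta}(1-e^{-\alpha})^{k_\alpha},\qquad u=|D|/D,\qquad\mbox{so that}\quad\delta=|D|^2\delta_Z .$$
The following Szeg\H o type formula is needed only in Section 4. For symmetric polynomials deep inside a chamber such formulas are due to Ruijsenaars \cite{Ru} and van Diejen \cite{vD}.

\begin{lemma}
If $\ip{\lambda}{\alpha}\ge N\ge1$ for all $\alpha\in R_\theta$, then $\|\psi_\lambda-u\psi^Z_\lambda\|_2^2\le CN^{-1/2}$.
\end{lemma}

\pf We may take $N$ large. Let $\ell$ and $\ell_Z$ be the leading coefficients of $E_\lambda$ and $E^Z_\lambda$. Since $\lambda$ and $\theta$ lie in a common closed chamber, the frequencies of $E_\lambda$ satisfy $\ip{\mu}{\theta}\le\ip{\lambda}{\theta}$. Those of $E^Z_\lambda\delta_Z$ satisfy this with equality, and those of $D-1$ satisfy $\ip{\mu}{\theta}<0$. Therefore
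$$\int\psi_\lambda\overline{u\psi^Z_\lambda}=\int DE_\lambda\overline{E^Z_\lambda}\,\delta_Z=\int E_\lambda\overline{E^Z_\lambda}\,\delta_Z=\ell/\ell_Z .$$
It remains to show $\ell_Z/\ell\le1+CN^{-1/2}$.

Let $r=1-N^{-1/2}$, let $q_\alpha(z)$ be the Taylor polynomial of degree $[cN]$ of $(1-rz)^{-k_\alpha}$, and let $q=\prod_{R_\theta}q_\alpha(e^{-\alpha})$. On $|z|=1$ we have $r|1-z|^2\le|1-rz|^2$, and the Taylor remainders decrease faster than any power of $N$. Hence $|qD|\le1+CN^{-1/2}$.

A frequency of $qE^Z_\lambda$ has the form $\mu-\beta$. Here $\mu\in{\rm conv}(W_Z\lambda)$ is a frequency of $E^Z_\lambda$, and $\beta$ is a sum of $l\le c|R|N$ elements of $R_\theta$. As $\ip{\mu}{\alpha}\ge N$ on $R_\theta$,
$$|\mu-\beta-o|^2-|\mu-o|^2\le-Nl+Cl^2,$$
which is negative for $l>0$ if $c$ is small. Thus $qE^Z_\lambda$ is $\ell_Ze^\lambda$ plus terms closer to $o$, and
$$\ell_Z/\ell=\int qE^Z_\lambda\overline{E_\lambda}\,\delta\le\|qE^Z_\lambda\|_{L^2(\delta)}\le\sup|qD| .$$

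\section{Proof of Theorem 1.1.}

Fix $\theta$ and $Z=Z(\theta)$. Call $\phi\in C^\infty(\fa)$ {\it adapted to} $N\ge1$ if $|\partial^\beta\phi|\le C_\beta N^{-|\beta|}$ for all $\beta$, and if on its support
$$|z|\le CN,\qquad\ip{\alpha}{z}\ge cN\quad(\alpha\in R_\theta).$$
Define $B_\phi\psi^Z_\lambda=\phi(\tilde\lambda)\psi_\lambda$. The kernel of this operator is
$$K_\phi(x,y)=\sum_\lambda\phi(\tilde\lambda)\psi_\lambda(x)\overline{\psi^Z_\lambda(y)} .$$
Let $d_W(x,y)=\min_w|wx-y|$, distances being taken on $\T$. The central estimate is

\begin{proposition}
If $\phi$ is adapted to $N$, then for every $m\ge0$
$$|K_\phi(x,y)|\le C_mN^n\big(1+Nd_W(x,y)\big)^{-m},$$
where $C_m$ depends on $\phi$ only through the constants $c$, $C$, $C_\beta$.
\end{proposition}

\pf The case $m=0$ follows from Lemma 2.3, applied to $R$ and to $Z$. It also settles bounded $N$, so let $N$ be large. For the moment let $o$ be any one of finitely many base points, and write $B^o_\phi$ for the operator $\psi^{Z,o}_\lambda\mapsto\phi(\lambda^o)\psi^o_\lambda$. We claim that in the situation of Lemma 2.1
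\begin{equation}\label{step}
B^{so}_\phi=B^o_\phi+N^{-1}\big(B^o_{\phi_1}+sB^o_{\phi_2}\big),
\end{equation}
with $\phi_1,\phi_2$ adapted to $N$, possibly with new constants.

\medskip\noindent
Suppose first that $H$ is not a wall of $Z$. Then $\psi^{Z,so}_\lambda=\psi^{Z,o}_\lambda$. On the support of $\phi$ we have $|h_H|\ge c'N$, so only $\lambda\notin H$ contribute. Thus (\ref{cross}) gives (\ref{step}) with the adapted functions
$$\phi_1=N\big((1-b_H^2)^{-1/2}-1\big)\phi,\qquad\phi_2=Nb_H(1-b_H^2)^{-1/2}\phi .$$

\noindent
Suppose next that $H$ is a wall of $Z$. The number $k_H$ is the same for both systems, and (\ref{cov}), applied to both, gives $B^{so}_\phi=sB^o_{\phi\circ s}s$. If $\phi(\lambda^o)$ or $\phi(s\lambda^o)$ is non-zero, then $\ip{\lambda-o}{\alpha}>0$ on $R_\theta$. In that case the eigenvalues for $R$ and $Z$ differ by
\begin{equation}\label{shift}
\lambda^o-\lambda^{Z,o}=\rho_\theta:=\frac12\sum_{\alpha\in R_\theta}k_\alpha\alpha .
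\end{equation}
This vector is fixed by $W_Z$, hence parallel to $H$. So the number $b$ in (\ref{refl}) is the same for $R$ and for $Z$. Using (\ref{refl}) first for $Z$ and then for $R$, we get
\begin{align*}
B^o_{\phi\circ s}\,s\psi^{Z,o}_\lambda&=-b\,\phi(s\lambda^o)\psi^o_\lambda+\sqrt{1-b^2}\,\phi(\lambda^o)\psi^o_{s\lambda}\\
&=\phi(\lambda^o)\,s\psi^o_\lambda+b\big(\phi(\lambda^o)-\phi(s\lambda^o)\big)\psi^o_\lambda .
\end{align*}
For all other $\lambda$ both sides vanish. This is (\ref{step}) with $\phi_1=0$ and
$$\phi_2(z)=Nb_H(z)\big(\phi(z)-\phi(sz)\big)=Nk_H\int_0^1(\partial_\nn\phi)\big(z-2th_H(z)\nn\big)\,dt ,$$
where $\nn=\nn_H(o)$. The first expression gives the support condition, because $W_Z$ permutes $R_\theta$. The second gives the bounds on the derivatives. The claim is proved.

\medskip\noindent
Return to the fixed base point and let $\mu$ belong to a basis of $\Lambda$. By (\ref{cov}),
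$$e^\mu B^o_\phi e^{-\mu}=B^{o+\mu}_{\phi(\cdot-\mu)},$$
and $N(\phi(\cdot-\mu)-\phi)$ is adapted. Join the alcoves of $o$ and $o+\mu$ by a finite chain of adjacent alcoves and apply (\ref{step}) at each wall. This gives
$$e^\mu B_\phi e^{-\mu}-B_\phi=N^{-1}\sum_gg\,B_{\phi_g},$$
where $g$ runs over a fixed finite subset of $G$ and the $\phi_g$ are adapted. If $w_g$ is the linear part of $g$, the kernels therefore satisfy
$$N\,|e^\mu(x-y)-1|\,|K_\phi(x,y)|\le\sum_g|K_{\phi_g}(w_g^{-1}x,y)| .$$
For some $\mu$ in the basis, $|e^\mu(x-y)-1|\ge c\,d_W(x,y)$. Since $d_W$ is $W$-invariant in $x$, the assertion follows by induction on $m$.

\bigskip\noindent
We next sum over dyadic $N$, and allow the operator to act along a subspace. Let $V\ne0$ be spanned by vectors of $\Lambda$, with $R\subset V\cup V^\perp$, and let $\theta\in V$. Write $z=z'+z''$ for the decomposition in $V\oplus V^\perp$. Call $\chi\in C^\infty(V)$ {\it admissible for} $\theta$ if
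$$|\partial^\beta\chi(z)|\le C_\beta(1+|z|)^{-|\beta|},\qquad\ip{\alpha}{z}\ge c|z|\quad(z\in{\rm supp}\,\chi,\ \alpha\in R_\theta),$$
and put $B_\chi\psi^Z_\lambda=\chi(\tilde\lambda')\psi_\lambda$.

\begin{proposition}
Let $1<p<\infty$. Let $v$ be $W$-invariant and belong to $A_p(\nu)$ for all $\nu$ in some basis of $V$. If $\chi$ is admissible, then $B_\chi$ and $B_\chi^*$ are bounded on $L^p(v)$. The bounds depend on $\chi$ only through $c$ and the $C_\beta$.
\end{proposition}

\pf The Hardy--Littlewood maximal operator $M_V$ along $V$ is dominated by a product of one-dimensional maximal operators in the basis directions. By Muckenhoupt's theorem $M_V$ is bounded on $L^p(v)$, and the restrictions of $v$ to almost all translates of $V$ are uniformly in $A_p$.

Let first $V=\fa$, and write $M=M_V$. Decompose $\chi=\sum_{j\ge0}\phi_j$ dyadically, so that $\phi_j$ is adapted to $2^j$ for $j\ge1$. The term $j=0$ is covered by Lemma 2.3 alone. Let $B$ be a partial sum of $\sum B_{\phi_j}$ and $K$ its kernel. By orthonormality these partial sums are uniformly bounded on $L^2$. For $2|x-x_0|\le d_W(x_0,y)$, the geometric mean of Proposition 3.1 and the H\"older estimate of Lemma 2.3 gives
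$$|K(x,y)-K(x_0,y)|\le C\sum_j\frac{2^{jn}(2^j|x-x_0|)^{\eta/2}}{(1+2^jd_W(x_0,y))^{n+1}}\le C\frac{|x-x_0|^{\eta/2}}{d_W(x_0,y)^{n+\eta/2}} .$$
The adjoint kernel obeys the same bound.

Suppose that $B$ is bounded on $L^r$. Given a ball, split $f$ into its part on the $W$-orbit of the doubled ball and the rest. The $L^r$ bound controls the first part and the kernel estimate the second. For the sharp maximal function this yields
\begin{equation}\label{sharp}
(Bf)^\#(x)+\Big|\int Bf\Big|\le C\sum_{w\in W}\big(M|f|^r(wx)\big)^{1/r}.
\end{equation}
Recall the Fefferman--Stein inequality $\|F-\int F\|_{L^p(v)}\le C\|F^\#\|_{L^p(v)}$, valid for $v\in A_p$. With $r=2$ and $v=1$ it shows that $B$ and $B^*$ are bounded on $L^p$ for $p>2$, and by duality for all $1<p<\infty$. So (\ref{sharp}) holds for every $r>1$. Choosing $r>1$ with $v\in A_{p/r}$ gives the weighted bounds.

For general $V$, let $R'=R\cap V$ and $R''=R\cap V^\perp$. The projections of $\Lambda$ to $V$ and $V^\perp$ are lattices, by rationality, and
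\begin{equation}\label{split}
\psi_\lambda(x)=\psi^{R'}_{\lambda'}(x')\,\psi^{R''}_{\lambda''}(x'').
\end{equation}
Indeed, the product of the two polynomials has frequencies in $\lambda+\mathbb ZR$. It is a normalized eigenfunction of $Y^o$ with eigenvalue $\tilde\lambda$ and positive leading coefficient. Since $R''\subset Z$, the function $\psi^Z_\lambda$ splits with the same second factor. Hence, for each fixed $x''$, $B_\chi$ and $B_\chi^*$ act as the corresponding operators for $R'$ on the torus $V/2\pi(\Lambda^*\cap V)$. Apply the case already proved on each coset of this subtorus, and integrate.

\bigskip\noindent
Calder\'on--Zygmund theory was applied to Jacobi transplantation in one variable by Ciaurri, Nowak and Stempak \cite{CNS}. Its use with the distance $d_W$ is familiar from Dunkl analysis \cite{DH}. The comparison of $R$ with $Z$ in (\ref{step}) is an analytic form of the parabolic reductions of Lusztig \cite{Lu} and of Bezrukavnikov and Etingof \cite{BE}.

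\medskip\noindent
By compactness of the unit sphere of $V$ there is a finite partition
\begin{equation}\label{part}
1=\chi_*+\sum_\theta\chi_\theta^2\qquad\mbox{on }V .
\end{equation}
Here $\chi_*$ has compact support, the $\theta\in V$ are non-zero, and $\chi_\theta$ is real and admissible for $\theta$. We may require each $\chi_\theta$ to be supported in a prescribed conical neighbourhood of $\theta$ and to vanish on a large ball.

Define $T_Re^\lambda=\psi_\lambda$ for $\lambda\in\Lambda$. We show by induction on $|R|$ that, under the hypotheses of Theorem 1.1,
\begin{equation}\label{nonsym}
T_R\ \mbox{ and }\ T_R^{-1}\ \mbox{ are bounded on }L^p(v).
\end{equation}
For $R=\emptyset$ the operator is the identity. Otherwise take $V={\rm span}\,R$. Then (\ref{part}) gives
\begin{equation}\label{factor}
T_R=B_*+\sum_\theta B_{\chi_\theta^2}\,T_{Z(\theta)},\qquad B_*e^\lambda=\chi_*(\tilde\lambda')\psi_\lambda .
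\end{equation}
By (\ref{split}), $B_*$ acts along $V$ with a bounded kernel, so $|B_*g|\le CM_Vg$. Each $Z(\theta)$ is a proper subsystem of $R$. So Proposition 3.2 and the induction hypothesis bound $T_R$. Since $T_R^{-1}=T_R^*$, and the hypotheses are preserved by $(p,v)\mapsto(p',v^{1-p'})$, (\ref{nonsym}) follows.

\medskip\noindent
It remains to pass to symmetric functions. Let $Q$ be the Fourier multiplier equal to $1/a_\lambda$ on $\Lambda_+$ and to $0$ elsewhere. By Lemma 2.2 it is a finite product of bounded monotone functions of the variables $\ip{\lambda}{\alpha^\vee}$. Each factor is an average of projections onto half-spaces $\ip{\lambda}{\alpha^\vee}\ge j$. These are uniformly bounded on $L^p(v)$, by the Hunt--Muckenhoupt--Wheeden theorem on the circles of direction $\alpha$. So $Q$ is bounded on $L^p(v)$.

Let $g=\sum_{\Lambda_+}c_\lambda e^\lambda$ and $F=\sum_{\Lambda_+}c_\lambda\varphi_\lambda$. Since $|W|^{-1}\sum_ww\psi_\lambda=a_\lambda\varphi_\lambda$, we have
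$$g=QT_R^{-1}F,\qquad F=|W|^{-1}\sum_{w\in W}w\,T_RQg .$$
Together with (\ref{nonsym}) this proves Theorem 1.1.

\section{Proof of Theorem 1.2.}

For $F=\sum c_\lambda\psi_\lambda$ put $S^R_NF=\sum_{\lambda\in N\Pi}c_\lambda\psi_\lambda$. Since $\Pi$ is $W$-invariant, $S^R_N$ commutes with $W$, and $S^R_N(\delta^{1/2}f)=\delta^{1/2}S_Nf$ for invariant $f$. By (\ref{conv}) and the Banach--Steinhaus theorem, mean convergence is equivalent to the uniform boundedness of $S^R_N$ on the invariant functions in $L^p(v)$, where $v=\delta^{1-p/2}$.

\bigskip\noindent
{\bf Sufficiency of (\ref{range}).} Condition (\ref{range}) says that $-1<(2-p)\kappa<p-1$. By (\ref{power}), $v\in A_p(\nu)$ for all facet normals $\nu$. This may fail in the root directions, so we transplant only as far as the multiplier requires.

\begin{lemma}
Let $\cal N$ be a finite $W$-invariant set of non-zero vectors of $\Lambda^*$. Let $v$ be a $W$-invariant weight which is in $A_p(\nu)$ for all $\nu\in\cal N$. Let $a\in\fa$ be fixed by $W$, and let $m$ be the indicator of
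$$\{\lambda:\ip{\lambda-a}{\nu}\le0\mbox{ for all }\nu\in{\cal N}\}.$$
Then the operator $M^R_m:\psi_\lambda\mapsto m(\lambda)\psi_\lambda$ is bounded on $L^p(v)$, uniformly in $a$.
\end{lemma}

\pf We use induction on $|\cal N|$, for all root systems at once. If $\cal N$ is empty, $m=1$. The $W$-fixed vectors $\mu\in\Lambda$ form a lattice in the fixed space of $W$, and $e^\mu\psi_\lambda=\psi_{\lambda+\mu}$ for them by (\ref{cov}). So we may assume $|a|\le C$.

The space $V={\rm span}\,\cal N$ is $W$-invariant, whence $R\subset V\cup V^\perp$. Choose (\ref{part}) so that, whenever $\chi_\theta(\tilde\lambda')\ne0$ and $\ip{\theta}{\nu}\ne0$, the number $\ip{\lambda-a}{\nu}$ has the sign of $\ip{\theta}{\nu}$. For such $\lambda$ we have $m(\lambda)=m_\theta(\lambda)$, where $m_\theta$ is either $0$ or the indicator belonging to ${\cal N}\cap\theta^\perp$. This set is smaller than $\cal N$ and is invariant under $W_{Z(\theta)}$. Now
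$$M^R_m=M^R_{m\chi_*(\tilde\lambda')}+\sum_\theta B_{\chi_\theta}\,M^{Z(\theta)}_{m_\theta}\,B_{\chi_\theta}^* .$$
Since $m$ depends only on $\lambda'$, the first operator acts along $V$ with a uniformly bounded kernel. The other terms are bounded by Proposition 3.2 and the induction hypothesis. This proves the lemma.

\medskip\noindent
Cover $\Pi$ by finitely many open balls with centres $\theta\in\Pi$. Take them so small that on the doubled ball the roots in $R_\theta$ stay positive and the facet inequalities which are strict at $\theta$ stay strict. Choose real smooth $\zeta_\theta$ supported in these balls with $\sum\zeta_\theta^2=1$ near $\Pi$. The functions $\zeta_\theta(\cdot/N)$ are uniformly admissible for $\theta$, with $V=\fa$. For large $N$,
$$S^R_N=\sum_\theta B_{\zeta_\theta(\cdot/N)}\,M^{Z(\theta)}_{m_\theta}\,B^*_{\zeta_\theta(\cdot/N)} .$$
Here $m_\theta$ is the indicator of Lemma 4.1 for the system $Z(\theta)$, with $a=N\theta$ and with $\cal N$ the set of primitive outer normals of the facets through $\theta$. The facet normals of $\Pi$ span $\fa$, so Proposition 3.2 and Lemma 4.1 give the uniform bound.

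\bigskip\noindent
{\bf Necessity of (\ref{range}).} By duality we may assume $p<2$. Then $v$ is bounded and $L^2\subset L^p(v)$. Let $\theta$ be a rational point of $\partial\Pi$ which is orthogonal to no root, and let $\Gamma=\bigcup_{t>0}t(\Pi-\theta)$. For a trigonometric polynomial $g=\sum c_\mu e^\mu$ put
$$g_\Gamma=\sum_{\mu\in\Gamma}c_\mu e^\mu,\qquad F_N=\sum_{w\in W}w\sum_\mu c_\mu\psi_{N\theta+\mu},$$
where $N\to\infty$ through integers with $N\theta\in\Lambda$. By Lemma 2.4 with $Z=\emptyset$,
\begin{equation}\label{limit}
F_N=\sum_ww(ue^{N\theta}g)+o(1),\qquad S^R_NF_N=\sum_ww(ue^{N\theta}g_\Gamma)+o(1)
\end{equation}
in $L^2$. In particular $\limsup\|F_N\|_{L^p(v)}\le|W|\,\|g\|_{L^p(v)}$. By the Riemann--Lebesgue lemma, $\bar ue^{-N\theta}S^R_NF_N$ tends weakly to $g_\Gamma$. Mean convergence therefore implies $\|g_\Gamma\|_{L^p(v)}\le C\|g\|_{L^p(v)}$.

Choose $\theta$ in the relative interior of a facet whose primitive normal $\nu\in\Lambda^*$ has $\kappa(\nu)=\kappa$. This is possible because the hyperplane of the facet misses $0$. Then $\Gamma$ is a half-space. The mean over the circles $\{x+t\nu\}$ is the difference of $g\mapsto g_\Gamma$ and a conjugate of this map by a character. So this mean is bounded on $L^p(v)$. Test it on truncations of $v^{1-p'}$ restricted to unions of circles. For almost all $x$ this gives
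$$\int_0^{2\pi}v(x+t\nu)\,dt\,\Big(\int_0^{2\pi}v(x+t\nu)^{1-p'}dt\Big)^{p-1}\le C .$$
The factors of $v$ with $\ip{\alpha}{\nu}=0$ cancel here. Let $x\to0$. By Fatou's lemma $|t|^{-(2-p)\kappa/(p-1)}$ is integrable near $0$. Hence $(2-p)\kappa<p-1$, and Part a) is proved.

\bigskip\noindent
{\bf Proof of Part b).} We use C. Fefferman's extension \cite{Fe} of the Carleson--Hunt theorem.

\medskip\noindent
{\bf Theorem A.} {\it Let $\Pi$ be a convex polytope with $0$ in its interior and $1<q<\infty$. Then $g\mapsto\sup_N|\sum_{\lambda\in N\Pi}\hat g(\lambda)e^\lambda|$ is bounded on $L^q(\T)$.}

\medskip\noindent
Put ${\cal C}^RF=\sup_N|S^R_NF|$. We show by induction on $|R|$ that
\begin{equation}\label{max}
\|{\cal C}^RF\|_r\le C\|F\|_q,\qquad1<r<q<\infty .
\end{equation}
Since finite sums are dense in $L^q$, this gives the first assertion of b). For $R=\emptyset$ use Theorem A. Otherwise write $F=T_Rg$ and use (\ref{factor}), with $V={\rm span}\,R$ of dimension $l$. By (\ref{nonsym}) the norms of $F$, $g$ and $T_Zg$ in $L^q$ are comparable. The term $B_*g$ contributes at most $CM_V{\cal C}^\emptyset g$.

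Fix $\theta$ and write $B=B_{\chi_\theta^2}$. The operator $B^0=T_ZT_R^{-1}B$ is bounded on $L^q$ and multiplies $\psi^Z_\lambda$ by $\chi_\theta^2(\tilde\lambda')$. Thus
\begin{equation}\label{comm}
S^R_NB=uS^Z_NB^0+(B-uB^0)S^Z_N .
\end{equation}
Both $B$ and $B^0$ act along $V$, so we estimate their kernels on the torus of $V$. Let $\chi_\theta^2=\sum\phi_j$ be the dyadic decomposition, in which only large $j$ occur. By (\ref{shift}) the $j$-th piece of $B^0$ is the operator of Proposition 3.1 with $R$ replaced by $Z$ and with the symbol $\phi_j(\cdot+\rho_\theta)$. Hence the kernel $L_j$ of the $j$-th piece of $B-uB^0$ obeys the bound of that proposition.

By the Cauchy--Schwarz inequality we also have $|L_j(x,y)|\le C2^{jl}\varepsilon_j(x)$, where
$$\varepsilon_j^2=2^{-jl}\sum_\lambda|\phi_j(\tilde\lambda)|^2|\psi_\lambda-u\psi^Z_\lambda|^2 .$$
Lemma 2.3 gives $\varepsilon_j\le C$, and Lemma 2.4 gives $\int\varepsilon_j^2\le C2^{-j/2}$. So $\Theta=\sum_j\varepsilon_j^{1/2}$ lies in $L^t$ for every $t<\infty$. The geometric mean of the two bounds for $L_j$ yields
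$$|(B-uB^0)h(x)|\le C\,\Theta(x')\sum_wM_Vh(wx).$$
Apply (\ref{comm}) to $T_Zg$, take the supremum over $N$, and use H\"older's inequality. The induction hypothesis, with an exponent between $r$ and $q$, now gives (\ref{max}).

\medskip\noindent
Let $R$ be irreducible and span $\fa$. By Schur's lemma, $\sum_{R_+}t_\alpha u_\alpha\otimes u_\alpha$ is the identity, where $u_\alpha=\alpha/|\alpha|$ and $t_\alpha=nk_\alpha/\gamma$. Under this condition Ball's form \cite{Bl} of the Brascamp--Lieb inequality states that
$$\int_\fa\prod f_\alpha(\ip{x}{u_\alpha})^{t_\alpha}dx\le\prod\Big(\int_\R f_\alpha\Big)^{t_\alpha},\qquad f_\alpha\ge0 .$$
Take $f_\alpha(t)=|\sin(|\alpha|t/2)|^{-2\tau\gamma/n}$ on a large interval and $0$ outside. This shows that $\delta^{-\tau}$ is integrable for $\tau<n/(2\gamma)$. For $1<q<p<2$,
$$\int|\delta^{1/2}f|^q\le\|f\|^q_{L^p(\delta)}\Big(\int\delta^{-\tau}\Big)^{1-q/p},\qquad\tau=\frac{q(2-p)}{2(p-q)} .$$
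If $p>p_0$ and $q$ is close to $1$, then $\tau<n/(2\gamma)$. Larger $p$ follow by inclusion, which completes b).

\bigskip\noindent
{\bf Proof of Part c).} Let $p=p_0$. Then $v^{1-p'}=\delta^{-n/(2\gamma)}\ge c|x|^{-n}$ is not integrable near $0$. Hence there are smooth $g_j\ge0$ with $\int g_j=1$, with supports shrinking to $0$, and with $\|g_j\|_{L^p(v)}\to0$.

Take for $\theta$ the given vertex, so that $\Gamma$ is a pointed rational cone. The generating series $\Sigma=\sum_{\mu\in\Gamma\cap\Lambda}e^\mu$ of such a cone is rational \cite[Chapter 3]{BR}: there are non-zero trigonometric polynomials with $q_1\Sigma=q_2$. Choose a closed ball $I$ on which $q_1q_2\ne0$. Then $\Sigma*g_j\to q_2/q_1$ uniformly on $I$. Truncating the Fourier series of the $g_j$, we find $\epsilon>0$ and trigonometric polynomials $g$ of arbitrarily small norm in $L^p(v)$ with $|g_\Gamma|\ge2\epsilon$ on $I$.

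Fix such a $g$. Put $G_N=\sum_ww(ue^{N\theta}g_\Gamma)$ and $A^2=\sum_w|wg_\Gamma|^2$. Then $|G_N|^2\le|W|A^2$, and $\int_I|G_N|^2A^{-2}\to|I|$ by the Riemann--Lebesgue lemma. So for large $N$ we have $|G_N|\ge A/2\ge\epsilon$ on a set of measure at least $|I|/(2|W|)$.

By (\ref{limit}), ${\cal C}^R$ is not continuous in measure at $0$ on the invariant functions in $L^p(v)$. Banach's continuity principle now provides an invariant $F\in L^p(v)$ with ${\cal C}^RF=\infty$ on a set of positive measure. The function $f=\delta^{-1/2}F$ proves c).

\section{A weighted transplantation theorem for the Dunkl transform.}

In this section $R\subset\R^n$ is the reduced root system of an arbitrary finite reflection group $W$, not necessarily crystallographic. The multiplicities are $k_\alpha\ge0$, and $\delta(x)=\prod_{R_+}|\ip{\alpha}{x}|^{2k_\alpha}$. We use the following facts about the Dunkl kernel $E_k$, see de Jeu \cite{dJ} and R\"osler \cite{Ro}.

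The kernel is entire and symmetric. It satisfies $E_k(wz,w\xi)=E_k(z,\xi)$, and $|E_k(z,\xi)|\le Ce^{|{\rm Re}\,z||\xi|}$ for real $\xi$. The Dunkl transform preserves the Schwartz class. With a suitable $c_k>0$, the operator
$$U_Rf(x)=\int\psi(x,\xi)f(\xi)\,d\xi,\qquad\psi(x,\xi)=c_k\,\delta(x)^{1/2}\delta(\xi)^{1/2}E_k(ix,\xi),$$
is unitary on $L^2(\R^n)$, and $U_\emptyset$ is the inverse Fourier transform. The equations defining $E_k$ take the form
\begin{equation}\label{dunkl}
\nabla_\xi\psi(x,\xi)=ix\,\psi(x,\xi)+\sum_{\alpha\in R_+}\frac{k_\alpha\alpha}{\ip{\alpha}{\xi}}\,\psi(x,s_\alpha\xi).
\end{equation}

Transplantation for $U_R$ is known in rank one, where Nowak and Stempak \cite{NS} reduce it to the Hankel transform, and hence for products of rank one systems. For general $W$ there are H\"ormander multiplier theorems, due to Dziuba\'nski and Hejna \cite{DH} and to Chang, Li, Wen and Wu \cite{CLWW}. We know of no transplantation theorem in that generality.

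\begin{theorem}
Let $1<p<\infty$ and let $v$ be a $W$-invariant weight on $\R^n$ with $v\in A_p(\alpha)$ for all $\alpha\in R$. Then $U_RU_\emptyset^{-1}$ and its inverse are bounded on $L^p(v)$.
\end{theorem}

\pf Roots with $k_\alpha=0$ do not affect $E_k$, so we discard them. Let $f=\delta^{1/2}h$ with $h$ smooth and supported in $|\xi|<N$. Then $U_Rf=\delta^{1/2}t$, where $t$ is a Schwartz function of exponential type at most $N$. Its Euclidean Fourier transform is supported in $|\xi|\le N$. The proof of Lemma 2.3 therefore applies, with $|\ip{\alpha}{x}|$ in place of $|1-e^\alpha|$. It gives both estimates of that lemma for all $N>0$, the sums being replaced by integrals over $|\xi|\le N$.

For $Z=Z(\theta)$ and $\phi$ adapted to $N>0$, the operator $U_R\,\phi\,U_Z^{-1}$ has the kernel
$$K_\phi(x,y)=\int\phi(\xi)\psi(x,\xi)\overline{\psi^Z(y,\xi)}\,d\xi .$$
The $\xi$-gradient of the integrand is integrable. Indeed, for $\alpha\in Z$ the integrand contains the factor $|\ip{\alpha}{\xi}|^{2k_\alpha}$, and the other hyperplanes miss the support of $\phi$. So this gradient has integral zero. Insert (\ref{dunkl}) for $R$ and for $Z$, and substitute $\xi\mapsto s_\alpha\xi$ in the terms coming from $\psi^Z$. Since $\psi(x,s_\alpha\xi)=\psi(s_\alpha x,\xi)$, the result is
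$$i(y-x)K_\phi(x,y)=K_{\nabla\phi}(x,y)+\sum_{\alpha\in R_+}k_\alpha\alpha\,K_{\phi_\alpha}(s_\alpha x,y),$$
where
$$\phi_\alpha(\xi)=\frac{\phi(\xi)-\phi(s_\alpha\xi)}{\ip{\alpha}{\xi}}\quad(\alpha\in Z),\qquad\phi_\alpha(\xi)=\frac{\phi(\xi)}{\ip{\alpha}{\xi}}\quad(\alpha\notin Z).$$
The functions $N\nabla\phi$ and $N\phi_\alpha$ are adapted to $N$. Iteration gives the estimate of Proposition 3.1.

Let $V={\rm span}\,R$. Write $1=\sum_\theta\chi_\theta$ on $V\setminus\{0\}$, with finitely many smooth $\chi_\theta$ which are homogeneous of degree $0$ and supported where $\ip{\alpha}{\xi}\ge c|\xi|$ for $\alpha\in R_\theta$. Then
$$U_RU_\emptyset^{-1}=\sum_\theta\big(U_R\,\chi_\theta(\xi')\,U_{Z(\theta)}^{-1}\big)\big(U_{Z(\theta)}U_\emptyset^{-1}\big).$$
All these transforms are Euclidean in $V^\perp$, so the first factor acts along $V$ only. Decompose $\chi_\theta$ dyadically, now with $j\in\mathbb Z$. The proof of Proposition 3.2, without the mean value term in (\ref{sharp}), bounds the finite partial sums uniformly on $L^p(v)$. They converge strongly in $L^2$, so the first factor is bounded by Fatou's lemma. Induction on $|R|$ bounds $U_RU_\emptyset^{-1}$, and duality bounds its inverse.

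\bigskip\noindent
The self-adjoint operator $L=U_R|\xi|^2U_R^{-1}$ acts on $W$-invariant functions as the Calogero--Moser Hamiltonian
$$-\Delta+\sum_{\alpha\in R_+}\frac{k_\alpha(k_\alpha-1)|\alpha|^2}{\ip{\alpha}{x}^2},$$
in the realization whose eigenfunctions behave like $\delta^{1/2}$ at the reflecting hyperplanes \cite{Ro}. For the symmetric group this is the $n$-particle operator $-\Delta+2k(k-1)\sum_{i<j}(x_i-x_j)^{-2}$.

\begin{corollary}
The wave operators $\Omega_\pm=\lim_{t\to\pm\infty}e^{itL}e^{it\Delta}$, taken as strong limits in $L^2$, extend to isomorphisms of $L^p(\R^n)$ for all $1<p<\infty$. The same holds on the spaces $L^p(v)$ of Theorem 5.1, and on their $W$-invariant subspaces.
\end{corollary}

\pf The Dunkl heat kernel is
$$c_k(2t)^{-\gamma-n/2}e^{-(|x|^2+|y|^2)/4t}E_k(x/2t,y),$$
see \cite{Ro}. Let $Q_t$ be multiplication by $e^{i|x|^2/4t}$ and let $J_tf=|2t|^{-n/2}f(\cdot/2t)$. Continuation to imaginary time gives
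$$e^{-itL}=e^{\mp i\pi(n+2\gamma)/4}\,Q_tJ_tU_R^{-1}Q_t,\qquad\pm t>0 .$$
The same formula holds for $R=\emptyset$. Hence
$$e^{itL}e^{it\Delta}=e^{\pm i\pi\gamma/2}Q_t^{-1}U_RU_\emptyset^{-1}Q_t .$$
As $Q_t\to I$ strongly, $\Omega_\pm=e^{\pm i\pi\gamma/2}U_RU_\emptyset^{-1}$. These operators commute with $W$, and Theorem 5.1 applies.

\bigskip\noindent
{\bf Remarks.} 1) In rank one the identification of wave operators with transplantation operators is known, see Bruneau, Derezi\'nski and Georgescu \cite{BDG}.

\medskip\noindent
2) By Corollary 5.2, for every bounded Borel function $m$ and $1<p<\infty$ the operators $m(L)$ and $m(-\Delta)$ have comparable norms on $L^p(\R^n)$. Thus $L$ has exactly the Euclidean $L^p$ spectral multipliers, for any number of particles and any $k\ge0$.

\end{document}
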